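\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Zero algebraic entropy and Liouville integrability of birational symplectic maps}
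\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deformed cluster mutations produce many birational symplectic maps, and the usual test for picking out
the integrable ones is the vanishing of the algebraic entropy. Beyond dimension two, the validity of
this test has been conjectural. We prove that, in any dimension, a birational symplectic map of zero
entropy is either algebraically integrable or has a clock: an abelian integral that behaves like the
independent variable of a non-autonomous equation. Clocks are excluded by a single non-resonant periodic
point satisfying a weak twist condition, such as an elliptic point with definite twist. Zero entropy
then yields a complete set of commuting rational first integrals. Examples show that clocks do occur,
even under Kolmogorov's nondegeneracy condition. The main tool is a theorem on the foliations
preserved by maps of zero entropy.
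\end{abstract}

\section{Lyness maps and algebraic entropy}

The Lyness map
$$
(x,y)\mapsto \left(y,\frac{ay+b}{x}\right)
$$
is orderly in two senses. It preserves the form $\rd\log x\wedge\rd\log y$ and a pencil of cubic curves,
so it is Liouville integrable; and the degrees of its iterates grow at most quadratically. For $b=a^2$ it
is the periodic cluster map of type $A_2$.

Hone and Kouloukas \cite{hk} made this example part of a general construction. Let $B=(b_{ij})$ be a
skew-symmetric exchange matrix, and replace the usual exchange relations by
\begin{equation}\label{mut}
x_k'x_k=M_k^+\,g_k\!\left(M_k^-/M_k^+\right),\qquad M_k^\pm=\prod_i x_i^{\max(\pm b_{ki},0)}.
\end{equation}
They showed that any sequence of such mutations which restores $B$ preserves
$\sum_{i<j}b_{ij}\,\rd\log x_i\wedge\rd\log x_j$. For nonzero rational $g_k$, dividing out the null
directions gives a birational symplectic map, and the problem is to decide when this map is integrable.
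In low rank one can find first integrals from an ansatz \cite{hk,hkm}. In higher rank this becomes
impractical. For the deformed maps of type $A_{2N}$, Grabowski, Hone and Kim \cite{ghk} have first
integrals when $N\leq 3$, and for general $N$ they prove instead that the degrees grow quadratically; see also
\cite{kim}.

Behind this substitution lies a general conjecture. For a birational map $\varphi$ of a smooth projective
variety of dimension $d$ with an ample divisor $L$, put $\deg\varphi^j=(\varphi^j)^*L\cdot L^{d-1}$.
The \emph{algebraic entropy} is $\lim_{j\to\infty} j^{-1}\log\deg\varphi^j$, and is a birational invariant.
Since the work of Veselov \cite{ves} and Bellon and Viallet \cite{bv}, its vanishing has been expected to
characterize integrability; in the cluster setting the conjecture is stated in \cite[Section 3]{fh}. For
surfaces, maps of zero entropy are understood through the theorems of Gizatullin \cite{giz} and Diller and
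Favre \cite{df}. These rely on the intersection form and on Riemann--Roch for surfaces. Our aim is to
settle the question for symplectic maps of any dimension.

Let $X$ be an irreducible complex variety of dimension $2n$, let $\om$ be a closed, generically
nondegenerate rational two-form, and let $\varphi$ be a birational map of $X$ with $\varphi^*\om=\om$.
Write $J\subset\C(X)$ for the field of rational first integrals. Its algebraic closure in $\C(X)$ is a finite
extension, which is fixed by an iterate of $\varphi$. We always pass to such an iterate; this does not
change the number of independent integrals. The \emph{generic level set} $Z$ is then the irreducible variety
over $\bar J$ with function field $\C(X)\otimes_J\bar J$.

We call $\varphi$ \emph{algebraically integrable} if $Z$ is isotropic and is birational to a commutative
algebraic group on which $\varphi$ acts by translation. There are then $2n-\dim Z\geq n$ independent rational
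integrals. If $\dim Z=n$ they are in involution and $\varphi$ is Liouville integrable, and otherwise $\varphi$ is
superintegrable.

The conjecture needs a qualification. A non-autonomous equation, such as a discrete Painlev\'e equation,
can have slow degree growth without being Liouville integrable, and it looks autonomous once its independent
variable is treated as a coordinate. We capture this as follows. A \emph{clock} for $\varphi$ consists of a
dominant rational map $\pi:Z\dashrightarrow A$ to a connected commutative algebraic group, with
$$
\pi\circ\varphi=\pi+c\qquad\text{for some }c\in A,
$$
and a nonzero invariant one-form $\theta$ on $A$ such that $\pi^*\theta$ vanishes on the kernel of $\om|_Z$.
The integral $\int\pi^*\theta$ advances by a constant at each step, like an angle variable, but it is constant
along every flow on $Z$ generated by a first integral.

\begin{thm}\label{main1}
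A birational symplectic map with zero algebraic entropy is either algebraically integrable or has a clock,
and not both.
\end{thm}

The second alternative can be excluded by a calculation at one point. Suppose that, on some model of $X$,
an iterate of $\varphi$ is a local isomorphism fixing a smooth point $x_*$ where $\om$ is regular and
nondegenerate. Suppose also that $x_*$ is \emph{non-resonant}: its multipliers are $\la_j^{\pm1}$, with
$\la_1,\dots,\la_n$ multiplicatively independent. In suitable formal Darboux coordinates this iterate takes
the Birkhoff normal form \cite[Appendix 7]{arn}
\begin{equation}\label{bnf}
z_j\mapsto\la_je^{h_j}z_j,\qquad w_j\mapsto\la_j^{-1}e^{-h_j}w_j,\qquad
h_j=\frac{\partial h}{\partial I_j},\qquad I_j=z_jw_j,
\end{equation}
where $h\in\C[[I_1,\dots,I_n]]$ has no terms of degree less than two. We call $x_*$ \emph{twisting} if $h$ does
not vanish identically on any line through the origin. If $X,\om,\varphi,x_*$ are real and all $|\la_j|=1$, we
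multiply $\om$ by a constant so that $w_j=\bar z_j$, and only real lines need be considered.
Thus $x_*$ is twisting as soon as finitely many homogeneous parts of $h$ have no common nontrivial zero.
This holds, for example, at a non-resonant elliptic point with definite twist.

\begin{thm}\label{main2}
A birational symplectic map in dimension $2n$ with a twisting periodic point has zero algebraic entropy if
and only if it is algebraically integrable. In that case it is Liouville integrable, with $n$ independent
rational first integrals in involution.
\end{thm}

For maps with parameters, such as those built from \eqref{mut}, the local condition has to be checked for only
one value of the parameters.

\begin{cor}\label{fam}
Let $(\varphi_s)_{s\in\cS}$ be an algebraic family of birational maps of $X$ preserving $\om$, where $\cS$ is smooth
and irreducible, and suppose that the generic member has zero entropy. Suppose that one member
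$\varphi_{s_0}$ has a twisting fixed point $x_*$, with the family regular at $(x_*,s_0)$. (If the real form of the
condition is used, the family and $s_0$ are to be real.) Then every member has $n$ independent rational first
integrals in involution.
\end{cor}

\begin{remark}
No Laurent property or singularity confinement is assumed. Both theorems come from a result on invariant
foliations of any dimension and codimension, Theorem \ref{folthm}. The closest earlier results of that kind
concern surfaces \cite{cf} and codimension one \cite{lprt}. Our proof combines a zero estimate in the manner of
Philippon \cite{phi} with differentiation in parameters, as used by Ein, K\"uchle and Lazarsfeld \cite{ekl}.
The idea of playing jets on $Z\times Z$ against a determinant that vanishes along the diagonal was suggested by
recent work on the nonvanishing problem (compare \cite{oai}), although no result from there is used.
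The group $A$ is constructed as by Bell, Moosa and Satriano \cite{bms}.
\end{remark}

Section 2 contains the main estimate. Theorem \ref{main1} is deduced in Section 3. In Section 4 we prove
Theorem \ref{main2} and its corollary, and give examples with clocks.

\section{Invariant foliations of zero entropy maps}

In this section $Z$ is any irreducible complex variety of dimension $d$, with function field $K$, and
$\varphi$ is a birational map of $Z$ with zero entropy. Put $\si=\varphi^*$. A \emph{foliation} is a $K$-subspace
$\cF\subset\Der K$ closed under the bracket. Let
$$
W=Z\times Z,\qquad \tau=\varphi\times\varphi,\qquad \cG=\cF\oplus\cF,
$$
and let $J_2\subset\C(W)$ be the field of first integrals of $\tau$. Unadorned tensor products are over $\C$.
We often use the following fact, under the name \emph{descent}: if a subspace of $F^N$ is stable under an
automorphism of the field $F$, then its reduced echelon basis has entries in the fixed field.

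\begin{thm}\label{key}
Let $\cF$ be a $\varphi$-invariant foliation of rank $a$, where $0\leq a<d$. Then it is impossible that
\begin{equation}\label{trans}
\Der\C(W)=\cG+\{D:\ DJ_2=0\}.
\end{equation}
\end{thm}

We shall build spaces of functions that are distorted very little by the first $M$ iterates of $\varphi$.
Assuming \eqref{trans}, no such function can vanish to high order at $M+1$ consecutive points of a generic orbit.
We then construct a determinant which does.

\subsection{Functions on frames}

Call a basis $\partial_1,\dots,\partial_d$ of $\Der K$ \emph{adapted} if its first $a$ members span $\cF$.
A \emph{frame} at a general point $z$ is a basis $e_1,\dots,e_a$ of $\cF_z$ together with a basis
$e_{a+1},\dots,e_d$ of $T_zZ/\cF_z$. Frames form a variety $\hat Z$ of dimension $q=d+a^2+(d-a)^2$.
Write $e_j=\sum_iy_{ji}\partial_i$, where $i$ and $j$ always lie in the same one of the blocks $[1,a]$ and
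$[a+1,d]$. The graded polynomial ring $S=K[y_{ji}]$ does not depend on the adapted basis. Since $\varphi$ acts on
frames, $\si$ extends to a graded automorphism of $S$.

Let $\nu$ be a divisorial valuation of $K$, with ring $O_\nu$. The module $\Der O_\nu$ is free of rank $d$, and
$\cF\cap\Der O_\nu$ is a direct summand, so $\Der O_\nu$ has an adapted basis. For $u\in S$, let $\nu(u)$ be the least
valuation of a coefficient of $u$ in such a basis. This is independent of the choice, and $\si$ permutes the
resulting valuations of $S$.

Take $Z$ smooth and projective, with a very ample effective divisor $L$. Divisors on different models are
compared on a common model, and their degree is the intersection number with $L^{d-1}$. Fix a reference adapted
basis. It is a basis of $\Der O_\nu$ for all but finitely many prime divisors $\nu$ of $Z$. Hence there is an
effective divisor $\Gamma$ on $Z$ such that, at each prime divisor of $Z$, the coefficients of any $u\in S$ in the
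reference basis have valuation at least $\nu(u)-\nu(\Gamma)\deg u$. Put
$$
C_0=1+\deg\Gamma .
$$
For an effective divisor $P$ on a smooth projective model, set $t=\deg P$ and
$$
R_m=\{u\in S:\ \deg u\leq tm,\ \ \nu(u)\geq-m\,\nu(P)\ \text{for all divisorial }\nu\}.
$$
Clearly $1\in R_1$ and $R_mR_{m'}\subset R_{m+m'}$.

\begin{lem}\label{spaces}
For each $M\geq1$ one can choose $P$ big, so that:
\begin{enumerate}
\item[(i)] there are $g_0=1,g_1,\dots,g_M\in K^*$ with $g_i^m\si^i(R_m)\subset R_{2m}$ for all $m$;
\item[(ii)] $R_1$ generates the field $\Frac S$, and $\dim R_m\sim\kappa m^q$ for some $\kappa>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L_j$ be the pullback of $L$ by $\varphi^j$, on a model where this map is a morphism. It is nef and effective.
Choose a rational $0<\la<1$ with $\la^M\geq2/3$, and put
$$
P_0=\sum_{j=0}^N\la^jL_j,\qquad E=\sum_{j=N+1}^{N+M}\la^jL_j .
$$
For $0\leq i\leq M$ we have $(\varphi^i)^*P_0\leq\frac32(P_0+E)$, so
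$2P_0-(\varphi^i)^*P_0\geq\frac12(L-3E)$. Since the entropy is zero, $\deg E\to0$ as $N\to\infty$.
By Siu's criterion \cite[Theorem 2.2.15]{laz}, $L-3E$ is big once $3d\deg E<L^d$. Fix such an $N$. For a sufficiently
divisible multiple $P$ of $P_0$, there are $g_i$ with $\mathrm{div}\,g_i+2P-(\varphi^i)^*P\geq0$. This gives (i).

Each $y_{ji}$ is the value on $e_j$ of a rational one-form. If the multiple is large enough, the product of this
form with some $f\in K^*$ is a section of $\Omega^1(P)$. Regular forms stay regular on higher models, so
$fy_{ji}\in R_1$. Also $H^0(P)\subset R_1$ generates $K$. On the other hand, if $P_Z$ is the pushforward of $P$
to $Z$, then
\begin{equation}\label{coeff}
\text{the reference coefficients of any }u\in R_m\text{ lie in }H^0\big(Z,m(P_Z+t\Gamma)\big).
\end{equation}
Thus $(R_m)$ is a graded linear series on $Z\times\mathbb P^{q-d}$ which defines a birational map. The dimensions
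of any such series have the stated asymptotics \cite{kk}.
\end{proof}

Let $0<\rho\leq1$. Give weight $\rho$ to $\partial_1,\dots,\partial_a$ and weight $1$ to the other $\partial_i$.
A point $x$ of $Z$ over a field $\Omega\supset\C$ is \emph{generic} if it lies on no proper subvariety defined
over $\C$. For $u\in S\otimes\Omega$, the \emph{order} $v_x(u)$ is the least weight of a word in the $\partial_i$ taking
$u$ to a function that is not identically zero on the frames at $x$. Equivalently, take formal coordinates at $x$
in which $\cF$ is spanned by the first $a$ coordinate fields; then $v_x(u)$ is the least weight of a monomial in the
Taylor series of the coefficients of $u$. Put
$$
\eps_\rho=\sup\{v_x(u)/m:\ m\geq1,\ 0\neq u\in R_m\otimes\Omega\}.
$$
Conditions on the order are linear, so $\eps_\rho$ depends on neither $x$ nor $\Omega$.

The multiplicity of an effective divisor at a point is at most its degree, so \eqref{coeff} gives
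\begin{equation}\label{eps1}
\eps_1\leq C_0t .
\end{equation}
The function $\eps_\rho$ is continuous, since $\eps_\rho\leq\eps_{\rho'}\leq(\rho'/\rho)\eps_\rho$ for $\rho\leq\rho'$.
There are asymptotically $(sm)^d/(d!\rho^a)$ monomials of weight less than $sm$, while $\dim H^0(mP)$ grows like
$m^d$. Hence $\eps_\rho$ is at least a positive multiple of $\rho^{a/d}$, and as $a<d$ we have
$\eps_\rho/\rho\to\infty$ when $\rho\to0$. So for any $C_1>C_0$ there is a $\rho<1$ with
\begin{equation}\label{epsrho}
\eps_\rho=C_1\rho t .
\end{equation}

The order in which the constants are chosen matters. With $Q=2q$, we first set
\begin{equation}\label{const}
C_3=4(Q+1)C_0+1,\quad C_2=2C_3(C_3+3),\quad C_1=4qC_2\,2^q(C_2+4)^q,
\end{equation}
and take an integer $M_0\geq Q!\,(C_1/C_0)^Q$. Next we apply Lemma \ref{spaces} with $M=QM_0$, which fixes $P$ and $t$.
Finally we fix $\rho<1$ by \eqref{epsrho}.

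\subsection{A zero estimate along orbits}

The spaces $U_m=R_m\otimes R_m$ consist of functions on $\hat W=\hat Z\times\hat Z$, which has dimension $Q$.
Let $\Omega$ be an algebraic closure of $\C(W)$, and let $x\in W(\Omega)$ be the tautological generic point.
For $i\in\Z$, write $\Phi_i\subset\hat W_\Omega$ for the fibre over $\tau^i(x)$, and $v_i$ for the order at
$\tau^i(x)$, defined using $\cG$. Taking a basis with independent initial forms in each tensor factor shows that
a nonzero $u\in U_m\otimes\Omega$ has
\begin{equation}\label{width}
v_i(u)\leq2\eps_\rho m,\qquad\text{and unweighted order at most }2\eps_1m\text{ at }\tau^i(x).
\end{equation}
For $0\leq i\leq M$ we put
$$
u^{(i)}=(g_i\otimes g_i)^m\,(u\circ\tau^i)\in U_{2m}\otimes\Omega,
$$
so that $v_0(u^{(i)})=v_i(u)$.

\begin{lem}\label{zero}
Assume \eqref{trans}. For any $m\geq1$, there is no nonzero $u\in U_m\otimes\Omega$ with
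$v_i(u)\geq C_3\rho tm$ for all $0\leq i\leq M$.
\end{lem}

\begin{proof}
Suppose that $u$ exists, and put $s=C_3\rho tm/(Q+1)$. The linear system $V=U_{2m}$ maps $\hat W$ birationally onto a
projective variety $\bar W$, and degrees are taken in this embedding. We only consider irreducible proper
subvarieties $Y\subset\hat W_\Omega$ that contain some $\Phi_l$. Such a $Y$ meets every dense open set defined over $\C$.
So it has a birational image in $\bar W$, meeting the smooth locus, and its transforms $\tau^iY$ are defined.

\emph{Step 1: the index.} Choose a basis of $\Der\C(W)$ whose first $2a$ members span $\cG$, with weights $\rho$ and $1$
as before. These derivations extend to $\Omega$, and we let them act on functions on $\hat W_\Omega$
\emph{through the coefficients in $\Omega$}. They preserve $V\otimes\Omega$, commute with composition by $\tau$, and kill
functions defined over $\C$. Let $\ind_Y(f)$ be the least weight of a word $D$ in these derivations such that $Df$ does
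not vanish on $Y$. The condition $\ind_Y(f)\geq r$ is $\Omega$-linear, by the Leibniz rule.

Let $c$ be the codimension of $Y$. Spread $Y$ out to $\mathcal Y\subset W'\times\hat W$, with $W'$ \'etale over $W$.
Near a general point of $\mathcal Y$, take analytic coordinates $(\alpha,\beta)$ on $W'$ in which the leaves of $\cG$
are $\beta=\text{const}$, and coordinates $\zeta$ on $\hat W$. The projection of $\mathcal Y$ to $\zeta$ is a
submersion, and its projection to $(\beta,\zeta)$ has constant rank. Hence, after a change of coordinates
$\beta\to\beta'(\beta,\zeta)$, $\alpha\to\alpha'(\alpha,\beta,\zeta)$, the variety $\mathcal Y$ is defined by the
vanishing of $b$ of the coordinates $\alpha$ and $c-b$ of the coordinates $\beta$, for some $b$. This change preserves
the span of the $\partial/\partial\alpha$, and their span together with the $\partial/\partial\beta$.
So $\ind_Y(f)$ is the least weight of a monomial in these $c$ normal coordinates that occurs in the expansion of $f$
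along $\mathcal Y$. The number $\ell_Y(r)$ of such monomials with weight less than $r$ satisfies
\begin{equation}\label{length}
\ell_Y(r)\geq\frac{r^c}{c!\,\rho^b},\qquad\text{with asymptotic equality as }r\to\infty .
\end{equation}
For $Y=\Phi_l$, since $\tau^l$ preserves $\cG$, the normal coordinates can be taken to be differences of foliated
coordinates of the variable point and of $\tau^l(x)$. Thus $\ind_{\Phi_l}=v_l$, and $\ind_Y\leq v_l$ whenever
$Y\supset\Phi_l$.

\emph{Step 2: a lower bound for degrees.} Let $V^k\subset U_{2mk}$ be spanned by products of $k$ elements of $V$.
On the subspace of $V^k\otimes\Omega$ where $\ind_Y\geq r$, each word $D$ of weight $r$ defines an $\Omega$-linear map
$f\mapsto Df|_Y$ to $(V^k\otimes\Omega)|_Y$. These maps are combinations of the Taylor coefficients of weight $r$, and they
determine those coefficients. So, to force $\ind_Y>r$, we need only as many of them as there are normal monomials of
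weight $r$. By \eqref{width}, no nonzero element has index greater than $\mu k$, where $\mu=4\eps_\rho m$. Therefore
$$
\dim V^k\leq\ell_Y(\mu k+1)\,\dim(V^k\otimes\Omega)|_Y .
$$
Letting $k\to\infty$ gives $\deg\bar W\leq\binom Qc\mu^c\rho^{-b}\deg Y$. Since $s\leq\mu$, it follows from
\eqref{length} that
\begin{equation}\label{low}
\ell_Y(s)\deg Y\geq\frac{(s/\mu)^Q}{Q!}\deg\bar W\geq\frac{\deg\bar W}{M_0};
\end{equation}
the last step uses $s/\mu=C_3/\big(4(Q+1)C_1\big)>C_0/C_1$.

\emph{Step 3: a periodic subvariety.} For $0\leq j\leq Q$, let $\cI_j\subset V\otimes\Omega$ be spanned by the $Du^{(i)}$
with $0\leq i\leq jM_0$ and $D$ a word of weight at most $js$. All of these vanish on $\Phi_0$, because
$v_0(u^{(i)})\geq(Q+1)s$. Let $n_j$ be the largest dimension of a component of the zero set of $\cI_j$ that contains some
$\Phi_l$. Then $Q>n_0\geq\dots\geq n_Q\geq0$, so $n_j=n_{j+1}$ for some $j<Q$. Take a component $Y\supset\Phi_l$ of this
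dimension for $\cI_{j+1}$.

If $f$ is one of the generators of $\cI_j$, if $0\leq i\leq M_0$, and if $D$ has weight at most $s$, then $D(f\circ\tau^i)$
is an element of $\cI_{j+1}$ multiplied by a function defined over $\C$. Hence
\begin{equation}\label{index}
\ind_{\tau^iY}(f)\geq s\qquad\text{for }f\in\cI_j,\ \ 0\leq i\leq M_0 .
\end{equation}
By the maximality of $n_j$, each $\tau^iY$ is a component of the scheme cut out by $\cI_j$, and by \eqref{index} its length
is at least $\ell_{\tau^iY}(s)$. The elements of $\cI_j$ are linear forms on $\bar W$. By B\'ezout's inequality, the sum
of length times degree over distinct components of this dimension meeting the smooth locus is at most $\deg\bar W$.
So, by \eqref{low}, the $M_0+1$ varieties $\tau^iY$ are not all distinct, and $\tau^pY=Y$ for some $p\geq1$.

\emph{Step 4: transversality.} Now $Y$ contains $\Phi_i$ for every $i\in l+p\Z$. Let $V_0\subset V\otimes\Omega$ consist of
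the functions vanishing on all these fibres. An element $\sum_r f_r\otimes\gamma_r$ vanishes on $\Phi_i$ exactly when
$\sum_r\gamma_r\,(f_r\circ\tau^i)$ vanishes on $\Phi_0$. These equations are defined over $\C(W)$, and $(\tau^p)^*$ permutes
them. By descent, $V_0$ is defined over the fixed field of $\tau^p$, which is algebraic over $J_2$. Thus every derivation that
kills $J_2$ preserves $V_0$.

By \eqref{index}, every word of length less than $s/\rho$ in the derivations from $\cG$ maps $u$ into $V_0$.
By \eqref{trans}, any differential operator of order less than $s/\rho$ is a combination of such words followed by
derivations that kill $J_2$. So all these operators map $u$ into $V_0$, and the unweighted order of $u$ at $\tau^l(x)$ is at
least $s/\rho>4C_0tm$. This contradicts \eqref{eps1} and \eqref{width}.
\end{proof}

\subsection{A determinant vanishing along graphs}

Filter the differential operators on $\Frac S$ by keeping the weights of the $\partial_i$, and giving weight zero to
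functions and to the $\partial/\partial y_{ji}$. Let $\cD_{<r}$ denote the operators of weight less than $r$; it does not
depend on the adapted basis. A \emph{standard operator} is a word in the derivations
$$
G_{jl}=\sum_iy_{ji}\frac{\partial}{\partial y_{li}},\qquad E_j=\sum_iy_{ji}\partial_i .
$$
The matrix $(y_{ji})$ is invertible, so the standard operators of weight less than $r$ span $\cD_{<r}$ over $\Frac S$.
A standard operator $\Delta$ of weight $r$ preserves $S$ and raises degrees by at most $r/\rho$. It also has the following
property.
\begin{itemize}
\item[($*$)] For each $\nu$ and $m$ there is an operator $\Delta'$ on $S$, with $\Delta'-\Delta\in\cD_{<r}$, such that
$\nu(\Delta'u)\geq-m\,\nu(P)$ for all $u\in R_m$.
\end{itemize}
To obtain $\Delta'$, write the same word in an adapted basis of $\Der O_\nu$, and conjugate it by a function $f\in K$ with
$\nu(f)=m\nu(P)$. Neither step alters the $G_{jl}$, and since $0<\rho<1$, each step alters $E_j$ only by terms of smaller weight.

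For $f\in S\otimes S$ and $j\geq0$, we define its order $o_j(f)$ along the graph of $\varphi^j$. Regard the second factor
as a ring of coefficients, let $x\in Z(K)$ be its tautological point, and put $o_j(f)=v_{\varphi^j(x)}(f)$. This is a
nonnegative valuation. It is unchanged by $\tau$, or by multiplication by $g\otimes g'$ with $g,g'\in K^*$, and
$o_j(f)=o_0\big((\si^j\otimes1)f\big)$. A standard operator of weight $r$ on either factor lowers $o_j$ by at most $r$;
for the second factor this is the equality of index and order from Step 1. Finally,
\begin{equation}\label{diag}
o_0\Big(\sum_kf_k\otimes f_k'\Big)\geq r\iff\sum_k\Delta(f_k)f_k'=0\ \text{ for all }\Delta\in\cD_{<r},
\end{equation}
because derivatives in the $y_{ji}$ at one frame detect vanishing at all frames over the same point.

\begin{lem}\label{half}
For large $m$ and each $0\leq j\leq M$, the subspace of $U_m$ on which $o_j\geq C_2\rho tm$ has dimension at least
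$\frac12\dim U_m$.
\end{lem}

\begin{proof}
Put $r=C_2\rho tm$, and let $N$ be the rank of $\cD_{<r}$ as a space of functionals on $R_{2m}\otimes\Frac S$.
This is the codimension of the subspace $v_x\geq r$ in $R_{2m}\otimes K$. By \eqref{epsrho}, there is a nonzero
$u_0\in R_{m_0}\otimes K$, for some fixed $m_0$, with $v_x(u_0)\geq\frac12C_1\rho tm_0$. Let
$e=\lceil2C_2m/(C_1m_0)\rceil$. Every element of $u_0^e\,(R_{2m-em_0}\otimes K)$ has order at least $r$, so
$$
N\leq\dim R_{2m}-\dim R_{2m-em_0}\leq\kappa(2m)^q\big(qC_2/C_1+o(1)\big).
$$

Choose a basis $\Delta_1,\dots,\Delta_N$ of these functionals from the standard operators, greedily in order of
increasing weight. Define $\C$-linear maps
$$
\psi_l:U_{2m}\to S,\qquad \psi_l\Big(\sum_kf_k\otimes f_k'\Big)=\sum_k\Delta_l(f_k)f_k' .
$$
On the common kernel of $\psi_1,\dots,\psi_{l-1}$, the map $\psi_l$ is unchanged if $\Delta_l$ is altered by an operator of
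smaller weight. By ($*$), it therefore sends this kernel into $R_{(C_2+4)m}$. By \eqref{diag}, the condition $o_0\geq r$ has
codimension in $U_{2m}$ at most
$$
N\dim R_{(C_2+4)m}\leq\big(\tfrac14+o(1)\big)\kappa^2m^{2q}=\big(\tfrac14+o(1)\big)\dim U_m,
$$
where we have used \eqref{const}. The map $f\mapsto(g_j^m\otimes1)(\si^j\otimes1)f$ embeds $U_m$ in $U_{2m}$ and turns
$o_j$ into $o_0$, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Assume \eqref{trans}. Fix $m$ as in Lemma \ref{half}, and put $N=\dim U_m$. Consider the maps $U_m\to S\otimes S$ given by
$$
f\mapsto(\Delta\otimes\tilde\Delta)f^{(i)},\qquad0\leq i\leq M,
$$
where $\Delta,\tilde\Delta$ are standard operators of total weight less than $C_3\rho tm$. Over the field $\C(\hat W)$ they
span the dual of $U_m$. Indeed, an element of their common kernel has $v_i\geq C_3\rho tm$ for $0\leq i\leq M$. These linear
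conditions are defined over $\C(W)$, and by Lemma \ref{zero} they have no nonzero solution.

Choose a basis $\Lambda_1,\dots,\Lambda_N$ from these maps, greedily in order of increasing weight. For a $\C$-basis
$f_1,\dots,f_N$ of $U_m$, put
$$
\Theta=\det\big(\Lambda_k(f_l)\big)\in S\otimes S .
$$
Then $\Theta\neq0$, and a change of the basis $(f_l)$ multiplies it by a constant. It is unchanged when each $\Lambda_k$ is
altered by functionals of smaller weight. So by ($*$), in either factor, $\nu(\Theta)\geq-2mN\nu(P)$ for every $\nu$.
Its degree in either factor is at most $(C_3+2)tmN$. Hence
$$
\Theta\in U_{m'},\qquad m'=(C_3+2)mN .
$$

Given $0\leq j\leq M$, choose the basis so that at least half of the $f_l$ have $o_j\geq C_2\rho tm$. Since
$o_j(\Lambda_kf_l)\geq o_j(f_l)-C_3\rho tm$, we obtain
$$
o_j(\Theta)\geq\big(\tfrac12C_2-C_3\big)\rho tmN=C_3\rho tm' .
$$
Thus $\Theta$ is a nonzero element of $R_{m'}\otimes\Frac S$ with order at least $C_3\rho tm'$ at each of
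$x,\varphi(x),\dots,\varphi^M(x)$. By linearity there is such an element with coefficients in $K$. Pulling it back to $W$
by the first projection contradicts Lemma \ref{zero}.
\end{proof}

\section{Level sets of symplectic maps}

To use Theorem \ref{key} we need to know the field $J_2$. The next lemma is a form of the construction in \cite{bms}.

\begin{lem}\label{factor}
Let $\varphi$ be a birational map of $Z$ with no nonconstant first integral. There is a connected commutative algebraic
group $A$, and a dominant rational map $\pi:Z\dashrightarrow A$ with $\pi\circ\varphi=\pi+c$, such that every first
integral $f(x,x')$ of $\varphi\times\varphi$ is a rational function of $\pi(x)-\pi(x')$.
\end{lem}

\begin{proof}
Take a finite set of generators $f_i$ of $J_2$ which is closed under exchanging the two factors. Let $\Sigma\subset Z$
consist of the points $z$ such that $\varphi$ is a local isomorphism along the whole orbit of $z$, and all the functions
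$f_i(\,\cdot\,,\varphi^jz)$ are defined. This set is invariant and Zariski dense. Let $K_1\subset K$ be generated by the
$f_i(\,\cdot\,,z)$ with $z\in\Sigma$.

Writing $f_i$ as a quotient of two elements of $K\otimes K$ is a linear problem for the coefficients in the first factor.
When the second variable is specialized to $\Sigma$, the equations have coefficients in $K_1$. So
$f_i\in\Frac(K_1\otimes K)$. By symmetry $f_i\in\Frac(K\otimes K_1)$, and the same argument then gives
$f_i\in\Frac(K_1\otimes K_1)$.

It follows that the $f_i(\,\cdot\,,z)$ have bounded degree on a model $Z_1$ of $K_1$. Since
$\si f_i(\,\cdot\,,z)=f_i(\,\cdot\,,\varphi^{-1}z)$, the map $\varphi$ induces a birational map of $Z_1$ whose iterates
have bounded degree. By Weil's regularization theorem (see \cite{bms}), on a suitable model this is the action of an element
$c$ of an algebraic group $A$ acting faithfully. We may assume that $c$ generates a dense subgroup, so $A$ is commutative.
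There are no invariant functions, so $A$ has a dense orbit by Rosenlicht's theorem, and $Z_1$ is birational to $A$.
Finally, a function on $A\times A$ invariant under $(c,c)$ is invariant under the diagonal subgroup.
\end{proof}

\begin{thm}\label{folthm}
Let $\varphi$ be a birational map of $Z$ with zero entropy and no nonconstant first integral, and let
$\pi:Z\dashrightarrow A$ be as in Lemma \ref{factor}. For every invariant foliation $\cF$ of positive codimension, there is
a nonzero invariant one-form $\theta$ on $A$ such that $\pi^*\theta$ vanishes on $\cF$.
\end{thm}

\begin{proof}
Let $\theta_i$ be the pullbacks to $Z$ of a basis of the invariant forms on $A$. By Theorem \ref{key}, some nonzero one-form in
the span of $\rd J_2$ vanishes on $\cG$. By Lemma \ref{factor}, it can be written as
$\sum_i\gamma_i(x,x')\big(\theta_i(x)-\theta_i(x')\big)$. Specializing $x'$, we see that some nontrivial combination
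$\sum_i\gamma_i\theta_i$ with $\gamma_i\in K$ vanishes on $\cF$. The space of such vectors $(\gamma_i)$ is stable under $\si$,
so by descent it contains a nonzero constant vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $Z$ be the generic level set. The field $\bar J$ is abstractly isomorphic to $\C$, so the preceding results apply over it.
The map induced on $Z$ has no nonconstant first integral. The degrees of its iterates are bounded by a constant multiple of
those on $X$, so it has zero entropy. Since $\om$ is closed, $\cF=\ker(\om|_Z)$ is an invariant foliation. If $Z$ is not
isotropic then $\cF$ has positive codimension, and Theorem \ref{folthm} supplies a clock.

Now suppose that $Z$ is isotropic. Then $\cF$ is the whole tangent space, so there is no clock. Contraction with $\om$ maps
the vector fields tangent to the level sets onto a $\si$-stable subspace of $\C(X)\otimes_J\Omega^1_J$. By descent, these vector
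fields have a basis $\xi_1,\dots,\xi_d$ with $\iota_{\xi_i}\om=\alpha_i\in\Omega^1_J$. The $\xi_i$ are invariant under
$\varphi$. They commute, because they kill $J$ and
$$
\iota_{[\xi_i,\xi_j]}\om=\mathcal L_{\xi_i}\alpha_j-\iota_{\xi_j}\rd\alpha_i=0 .
$$
Let $\mathfrak g$ be their span over $\bar J$. Each function $\pi^*\theta(\xi_i)$ is invariant, hence constant on $Z$, so
$\pi$ induces a linear surjection $\mathfrak g\to\Lie A$. If this had a kernel, a complement to the kernel would span an
invariant foliation of positive codimension on which no nonzero $\pi^*\theta$ vanishes. This is excluded by
Theorem \ref{folthm}, so $\pi$ is generically finite.

The branch locus of the normalization of $A$ in the function field of $Z$ is invariant under $c$, so it is empty. A connected
finite \'etale cover of $A$ is again a commutative algebraic group, and any lift of a translation is a translation. Hence
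$\varphi$ is algebraically integrable.
\end{proof}

\section{Periodic points with twist}

\subsection{Clocks in normal form}

After passing to an iterate, let $x_*$ be a non-resonant fixed point with normal form \eqref{bnf}. Put
$$
\mathcal K=\Frac\C[[z,w]]\supset\C(X),\qquad\mathcal K_0=\Frac\C[[I]].
$$
Using $z,I$ as coordinates, we have the commuting derivations
$$
\delta_j=z_j\frac{\partial}{\partial z_j}-w_j\frac{\partial}{\partial w_j},\qquad
\frac{\partial}{\partial I_j}=\frac1{z_j}\frac{\partial}{\partial w_j}.
$$

\begin{lem}\label{formal}
If $f\in\mathcal K$ and $\si f-f\in\mathcal K_0$, then $f\in\mathcal K_0$, and so $\si f=f$.
\end{lem}

\begin{proof}
Write $f=u/v$ with $u,v\in\C[[z,w]]$, and $\si f-f=e_1/e_2$ with $e_i\in\C[[I]]$. For every $r\in\Z$,
$$
e_2\,(v\,\si^ru-u\,\si^rv)=r\,e_1\,v\,\si^rv .
$$
Let $u_\chi$, $\chi\in\Z^n$, be the components of $u$ in the joint eigenspaces of the $\delta_j$. Then
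$\si^ru=\sum_\chi\la^{r\chi}e^{r\chi\cdot\nabla h}u_\chi$, and likewise for $v$. Each Taylor coefficient of the displayed
identity is an exponential polynomial in $r$, and the numbers $\la^\chi$ are distinct. So the identity holds for each
$\chi$ separately, and $r=0$ gives $vu_\chi=uv_\chi$. Choose $\chi$ with $v_\chi\neq0$. The corresponding eigenspace is a
monomial times $\C[[I]]$, so $f=u_\chi/v_\chi\in\mathcal K_0$.
\end{proof}

In particular $J\subset\mathcal K_0$. Hence all first integrals are in involution, and the $\delta_j$ kill $J$. Up to a constant
factor, the Hamiltonian vector field of $H\in J$ is $\xi_H=\sum_j(\partial H/\partial I_j)\,\delta_j$, and it lies in
$\ker(\om|_Z)$.

\begin{lem}\label{line}
Suppose that $x_*$ is twisting. Let $\vartheta\in\Omega^1_{\C(X)/J}$ be a closed, $\varphi$-invariant relative one-form with
$\vartheta(\xi_H)=0$ for all $H\in J$. Then $\vartheta(\delta_j)=0$ for all $j$.
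\end{lem}

\begin{proof}
Each $a_j=\vartheta(\delta_j)$ is invariant, so it lies in $\mathcal K_0$. The derivation
$\eta=\sum_ja_j\,\partial/\partial I_j$ kills $J$, because $\eta(H)=\vartheta(\xi_H)$. Therefore
$f=\vartheta(\eta)\in\mathcal K$ is defined. From \eqref{bnf} we have
$\si\eta\si^{-1}=\eta-\sum_j\eta(h_j)\delta_j$, so
$$
\si f-f=-\sum_ja_j\,\eta(h_j)\in\mathcal K_0 .
$$
By Lemma \ref{formal}, this sum vanishes and $f\in\mathcal K_0$. Since $\vartheta$ is closed and $[\eta,\delta_j]=0$, we also
have $\eta(a_j)=\delta_j(f)=0$. Applying $\eta$ repeatedly to the vanishing sum gives
$$
\sum_{j_1,\dots,j_r}a_{j_1}\cdots a_{j_r}\,\frac{\partial^rh}{\partial I_{j_1}\cdots\partial I_{j_r}}=0
\qquad\text{for all }r\geq2 .
$$
Suppose that $(a_j)\neq0$. The equations are homogeneous in the $a_j$, so we may clear denominators. Take the homogeneous part
of lowest degree of the vector $(a_j)$, and evaluate it at a real point where it is nonzero. The resulting vector is a zero of
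every homogeneous part of $h$, contrary to the twisting condition. In the real elliptic case we apply this argument to the real and
imaginary parts of $\vartheta$. For a real form the $a_j$ are purely imaginary, so the line obtained is real.
\end{proof}

\subsection{An arithmetic argument}

Suppose that $(\pi,\theta)$ is a clock. It is defined over a finite extension $J'$ of $J$. Taking a basis $e_l$ of this
extension, write
\begin{equation}\label{comp}
\pi^*\theta=\sum_le_l\,\vartheta_l,\qquad\vartheta_l\in\Omega^1_{\C(X)/J}.
\end{equation}
Each $\vartheta_l$ is closed and invariant, and vanishes on the $\xi_H$. Also, $c$ generates a dense subgroup of $A$, because
there are no first integrals on $Z$.

If all the $\vartheta_l(\delta_j)$ vanish then, formally, the clock stands still. This is not at once a contradiction, since the
kernel of $\theta$ need not be tangent to an algebraic subgroup. To deal with it we use three known results.

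\begin{itemize}
\item[(A)] An analytic self-map of the closed $p$-adic unit polydisc, whose power series is congruent to the identity modulo
$p^2$, is the time-one map of an analytic flow with time in $\Z_p$ \cite{poo}.
\item[(B)] Let $G$ be a commutative algebraic group over $\bar\Q$, and $V\subset\Lie G$ a proper subspace defined over $\bar\Q$.
If $\gamma\in G(\bar\Q)$ has its $p$-adic logarithm in $V\otimes_{\bar\Q}\C_p$, then $\gamma$ lies in an algebraic subgroup of
smaller dimension. This is the $p$-adic form of W\"ustholz's analytic subgroup theorem, due to Matev and to Fuchs and Pham
\cite[Theorem 2.2]{fp}.
\item[(C)] Let $\mathcal Y$ be a geometrically irreducible variety over a number field $k$, with a dominant, generically finite
map to $\mathbb A^N$. At points lying over the complement of a thin subset of $k^N$, specialization preserves the geometric
endomorphism algebra of a given abelian variety over $k(\mathcal Y)$. It is also injective on a given finitely generated group of
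points of an abelian variety or a torus. See \cite[Sections 10.6 and 11.1]{ser} and \cite{noo}.
\end{itemize}
The complement of a thin set is dense at every finite place. Indeed, the integral points do not form a thin set \cite{ser}, and
thinness is preserved by affine changes of coordinates.

\begin{lem}\label{tick}
If $x_*$ is non-resonant and $(\pi,\theta)$ is a clock, then $\vartheta_l(\delta_j)\neq0$ for some $l$ and $j$.
\end{lem}

\begin{proof}
Suppose not. Enlarge $J'$ so that the linear part of $A$ splits and all endomorphisms of its abelian quotient $\bar A$ are
defined. All the data, including the $\la_j$, are defined over a finitely generated field $F\subset\C$, and then so is the
normal form. Write $F=k(\cS)$, with $\cS$ geometrically irreducible over a number field $k$. Spread $X$ out to $\cX\to\cS$, so that
$x_*$ becomes a section fixed by $\varphi$, and let $\cX'\to\cX$ be the generically finite cover defined by $J'$. A general point
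$y\in\cX'$ gives specializations $A_y$, $c_y$ and $\theta_y\neq0$. We enlarge $k$ when necessary.

Choose a general $k$-point of the fixed section, and a place above a prime $p$ at which the derivative of $\varphi$ at this
point is integral and invertible. Replace $\varphi$ by an iterate and rescale local coordinates, chosen so that the section is a
coordinate subspace. By (A), on a small polydisc $\varphi$ is then the time-one map of an analytic vector field $\xi$, namely
the limit of $(\si^r-1)/r$ as $r\to0$ in $\Z_p$. It kills all first integrals.

A $p$-adic point of $\cS$ that is generic over $k$ defines an embedding of $F$. On the fibre over such a point, \eqref{bnf} shows
that the Taylor series of $\xi$ at $x_*$ is $\sum_j(\log_p\la_j+h_j)\,\delta_j$. So $\vartheta_l(\xi)=0$ on that fibre. These
fibres are dense, and hence $\vartheta_l(\xi)=0$ throughout the polydisc. The flow lifts to $\cX'$, and there is a nonempty
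$p$-adic open set $\cU\subset\cX'$ on which all the data are regular and $\pi^*\theta(\xi)=0$. Differentiating
$\pi(\varphi^ry)=\pi(y)+rc_y$ at $r=0$ gives
$$
\theta_y(\log_pc_y)=0\qquad\text{for }y\in\cU .
$$
By (B), there is no algebraic point $y\in\cU$ for which $c_y$ generates a dense subgroup of $A_y$.

We now produce such a point. Every nontrivial connected commutative algebraic group has a quotient which is a nonzero abelian
variety, $\mathbb G_m$ or $\mathbb G_a$. So if $c_y$ does not generate a dense subgroup, it is killed by a nonzero homomorphism from
$A_y$ to $\bar A_y$, $\mathbb G_m$ or $\mathbb G_a$. No such homomorphism exists at the generic point.

Choose a generically finite map $\cX'\dashrightarrow\mathbb A^N$ which is \'etale at a point of $\cU$, and apply (C).
Homomorphisms to $\bar A_y$ are endomorphisms of $\bar A_y$. Outside a thin set they come, up to a multiple, from $\bar A$, and
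specialization is injective on the images of $c$ under $\mathrm{End}\,\bar A$. Homomorphisms to $\mathbb G_m$ are those characters
of the linear part whose extension classes in $\mathrm{Pic}^0\bar A_y$ vanish. Outside a thin set, specialization is injective on
the group of these classes, and on the group of values at $c$ of the characters of $A$. Finally, homomorphisms to $\mathbb G_a$ form
the kernel of a linear map with values in $H^1(\bar A_y,\mathcal O)$. On a dense Zariski open set this kernel has constant rank, and
evaluation at $c_y$ is injective on it.

Thus $c_y$ generates a dense subgroup for all $y$ over the complement of a thin set. Some of these points lie in $\cU$, which is
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lemma \ref{line}, applied to the forms in \eqref{comp}, and Lemma \ref{tick} show that there is no clock. So if the entropy is
zero then $\varphi$ is algebraically integrable, by Theorem \ref{main1}, and $J$ has transcendence degree at least $n$. Its elements
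are in involution, so the degree is exactly $n$.

Conversely, if $\varphi$ is algebraically integrable then its iterates have bounded degree on $Z$, and it acts trivially on the
space of level sets. The first dynamical degree of a fibred map is the larger of those on the base and on the generic fibre
\cite{dn}, so the entropy is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fam}]
The multipliers at $x_*$ are distinct and different from $1$. So the fixed point and its multipliers vary analytically near $s_0$,
and in the real case the point remains elliptic for real $s$. Resonances occur only on a countable union of proper analytic subsets.
Finitely many homogeneous parts of $h$ already have no common nontrivial zero (real zero, in the real case), and this is an open
condition. Hence Theorem \ref{main2} applies at a very general $s$ near $s_0$, and therefore to the generic member. So the field
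$\tilde J$ of first integrals on $X\times\cS$ is Poisson commutative, of transcendence degree $n$ over $\C(\cS)$.

Given $s_1\in\cS$, blow it up, and let $E$ be the exceptional divisor. The valuation along $X\times E$ is invariant, and its residue
field has transcendence degree $2n$ over $\C(E)$. Passing to residue fields cannot increase the transcendence degree of either
$\tilde J/\C(\cS)$ or $\C(X\times\cS)/\tilde J$. So the residue field of $\tilde J$ has transcendence degree $n$ over $\C(E)$. It consists
of commuting first integrals of $\varphi_{s_1}$, and it remains only to specialize to a general point of $E$.
\end{proof}

\subsection{Two maps with a clock}

In type $A_2$, two successive mutations \eqref{mut} at the same node multiply one variable by an arbitrary rational function of the
other. So
\begin{equation}\label{ex2}
(x,y)\mapsto\big(\la x,\ (1+x)y\big)
\end{equation}
is a deformed cluster map, and its degrees grow linearly. Suppose that $\la$ is not a root of unity, and expand a first integral
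as $\sum_jf_j(x)y^j$. Then $(1+x)^jf_j(\la x)=f_j(x)$. Comparing degrees gives $f_j=0$ for $j\neq0$, and $f_0$ is constant.
So there is no nonconstant integral, and $\rd\log x$ is a clock. The second alternative in Theorem \ref{main1} is therefore needed.

\begin{remark}
In Theorem \ref{main2} the twisting condition cannot be replaced by Kolmogorov's condition that the Hessian of $h$ be nondegenerate.
Take $\la_1,\la_2$ multiplicatively independent. The map
$$
(x_1,x_2,x_3,x_4)\mapsto\big(x_1,\ \la_1x_2x_4(1+x_3),\ x_1x_3,\ x_4(1+x_3)\big)
$$
preserves $\om=\rd\log x_2\wedge\rd\log x_1+\rd\log x_3\wedge\rd\log x_4$, and its degrees grow at most cubically. For fixed
$x_1$ it induces \eqref{ex2} on the $(x_3,x_4)$-plane. So the generic level set dominates that plane and is not isotropic, and
the map has no pair of independent commuting rational integrals.

In the chart $x_1=\la_2+x_2v$, $x_4=1+x_3u$, the form $\om$ is regular and nondegenerate at the fixed point $x_2=x_3=v=0$,
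$u=(\la_2-1)^{-1}$. Put
$$
G=\sum_{j\geq1}\frac{(-1)^{j-1}x_3^j}{j^2(x_1^j-1)},\qquad G_i=x_i\frac{\partial G}{\partial x_i}.
$$
Then $\si G_3=G_3+\log(1+x_3)$ and $\si G_1=G_1-\si G_3$. It follows that the formal Darboux coordinates given by
$$
z_1=x_2e^{G_1},\qquad z_2=x_3,\qquad I_1=\log(x_1/\la_2),\qquad I_2=\log x_4-G_3
$$
bring the map to the form \eqref{bnf} with $h=I_1I_2$. The Hessian is nondegenerate, but $h$ vanishes on two lines.
\end{remark}

\section{Concluding remarks}

For birational symplectic maps, the entropy test fails to imply integrability only when the map contains a time variable of its own,
and one twisting periodic point rules this out. Theorem \ref{main1} applies without further hypotheses to every map of zero entropy
built from \eqref{mut} with rational $g_k$, whatever the quiver. For families whose entropy is already known to vanish, such as those
in \cite{ghk}, Corollary \ref{fam} reduces Liouville integrability to finding a twisting fixed point of one member. We have not carried
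out that local calculation for those families in arbitrary rank.

The proof shows that first integrals exist, but it gives no formula for them and no Lax pair. It also leaves open the structure of
the maps that have a clock. The dynamics on the fibres of $\pi$ is then non-autonomous, and it would be of interest to know whether it is
always built from linearizable equations and higher-dimensional analogues of the discrete Painlev\'e equations. Finally, the fixed point in
our last example is not a real elliptic point, and we do not know whether the twisting condition is needed at a non-resonant point of that kind.

\end{document}
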